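\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{n^{-\omega(1)}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{Sampling the Critical Hardcore Model\\ Faster than Glauber Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On graphs of maximum degree $\Delta$, sampling from the hardcore model is tractable up to the fugacity $\lambda_c(\Delta)$ and intractable beyond it. At the threshold the Glauber dynamics slows down: it can need $\Omega(n^{3/2})$ steps on $n$ vertices, and the best known upper bound is $\tilde O(n^{2+1/(\Delta-2)})$. We show that this lower bound can be beaten by a different algorithm. For every $\Delta\ge3$, we sample the critical hardcore model on every graph of maximum degree $\Delta$ in time $O(n^{3/2-c})$, where $c=c(\Delta)>0$. The algorithm flips clusters proposed by belief propagation. Our analysis rests on a birthday paradox for chords of non-backtracking walks. This also gives $\ell_\infty$-spectral independence $O(\sqrt{n/\Delta})$ at criticality, proving a conjecture of Chen and Jiang.
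\end{abstract}

\section{Introduction}

The \emph{hardcore model} on a graph $G=(V,E)$ with \emph{fugacity} $\lambda>0$ gives each independent set $X$ probability proportional to $\lambda^{|X|}$. It is the standard example of a computational phase transition. For maximum degree $\Delta\ge3$, the transition takes place at the tree-uniqueness threshold
\[
\lambda_c=\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}}.
\]
For fixed $\lambda<\lambda_c$, approximate counting and sampling take polynomial time \cite{Wei06}, and the single-site \emph{Glauber dynamics} mixes in $O(n\log n)$ steps \cite{ALO20,CLV21,CE22}. For fixed $\lambda>\lambda_c$, there is no polynomial-time sampler unless $\mathsf{RP}=\mathsf{NP}$ \cite{Sly10,SS14,GSV16}.

The cost of sampling at $\lambda=\lambda_c$ has been studied through the Glauber dynamics. Chen, Chen, Yin and Zhang \cite{CCYZ25} proved that it mixes in polynomial time. Chen and Jiang \cite{CJ26} lowered the bound to $\tilde O(n^{4+4/(\Delta-2)})$, and Ju, Liu and Yin \cite{JLY26} lowered it to $\tilde O(n^{2+1/(\Delta-2)})$. The last work also shows where this approach must end: for every fixed $\Delta$, the Glauber dynamics needs $\Omega(n^{3/2})$ steps on some graphs. Our main result is a sampler that is polynomially faster than this on all graphs.

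\begin{theorem}\label{thm:main}
For every $\Delta\ge3$ there are $c>0$ and a randomized algorithm with the following property. Given an $n$-vertex graph of maximum degree at most $\Delta$, it runs in expected time $O(n^{3/2-c})$. Its output is within total variation distance $O(n^{-10})$ of the hardcore distribution with fugacity $\lambda_c(\Delta)$.
\end{theorem}

Time counts arithmetic operations and draws of standard random variables. The closest earlier result is Miao's near-linear sampler for the zero-field ferromagnetic Ising model at its tree threshold \cite{Mia26}. That model is tractable at all temperatures, and the sampler uses its nonnegative even-subgraph expansion. The corresponding expansion of the hardcore model has terms of both signs.

Our second result concerns the total influence of a vertex (see Section~\ref{sec:SI}). Chen and Jiang \cite[Remark 1.2]{CJ26} conjectured that it is $O(\sqrt n)$ at criticality, after withdrawing an earlier proof.

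\begin{theorem}\label{thm:SI}
There is an absolute constant $C$ such that, on every $n$-vertex graph of maximum degree at most $\Delta$ and for every $\lambda\le\lambda_c(\Delta)$, the hardcore model satisfies $\ell_\infty$-spectral independence and coupling independence with constant $C(1+\sqrt{n/\Delta})$.
\end{theorem}

The same bound for the largest eigenvalue of the influence matrix is proved in \cite{JLY26}, where the order $\sqrt n$ is shown to be optimal for each fixed $\Delta$. For total influence in the Ising model, see \cite{BGJ26,Pei26}.

\paragraph{Proof overview.}
One round of our sampler freezes a random fraction $\eta$ of the occupied vertices, as in the field dynamics \cite{CFYZ21}. The remaining model is at distance about $\eta$ from criticality, so the Glauber dynamics would need about $1/\eta$ sweeps to resample it. We flip alternating clusters instead, in the spirit of \cite{Wol89,RMC98}. A round costs $O(n\log n)$, and a Metropolis filter makes it exactly reversible. The analysis has two parts.
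\begin{itemize}
\item Where the graph resembles a regular tree, our clusters have almost the law of the disagreement clusters \cite{BS94} of two independent samples. There a round is nearly as effective as exact resampling.
\item We follow covariances through the localization process of \cite{CE22}, losing only an arbitrarily small power of $n$, and show that the rest of the graph contributes little. Worst-case spectral independence loses too much here, so we compute exactly how a frozen vertex damps influences.
\end{itemize}
Both parts use an estimate on the chords of a non-backtracking walk (Lemma~\ref{lem:fork}). The analogous question for self-intersections, asked by Alon and Peres, is treated in \cite{BGJ26,Doz26}.

\begin{remark}
Our constant $c$ is small and we have not optimized it. We do not know whether near-linear time is possible.
\end{remark}

\section{Preliminaries}

Write $d=\Delta-1$ and $\lambda_t=e^{-t}\lambda_c$. For an induced subgraph $H$, let $\mu_{H,t}$ be the hardcore distribution on $H$ with fugacity $\lambda_t$. A model with vertex-dependent fugacities has \emph{slack} $t$ if all of them are at most $\lambda_t$. We identify sets with indicator vectors and write $N[S]$ for the closed neighborhood of $S$.

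Except in Theorem~\ref{thm:SI}, constants $C,c>0$ may depend on $\Delta$ and on other fixed parameters, and $n$ is large. When the fugacities lie in $[\lambda_2,\lambda_c]$, all occupation probabilities lie in $[c,1-c]$. \emph{With high probability} means with probability $1-\negl$, uniformly over graphs.

\subsection{Spectral independence and the tree recursion}\label{sec:SI}

The \emph{influence} of $v$ on $u$ is $\Psi(v,u)=\Pr[X_u=1\mid X_v=1]-\Pr[X_u=1\mid X_v=0]$. A model has \emph{$\ell_\infty$-spectral independence} with constant $C$ if $\sum_u|\Psi(v,u)|\le C$ for every pinning and every free vertex $v$ \cite{ALO20}. It has \emph{coupling independence} with constant $C$ if the two conditional laws can always be coupled at expected Hamming distance at most $C$. The second property implies the first. A pinning leaves a hardcore model on an induced subgraph.

We use the following form of the self-avoiding walk tree \cite{Wei06}. Its root is a pair $(H,v)$. If $u_1,\dots,u_k$ are the neighbors of $v$ in $H$, in any order, the children are $(H_i,u_i)$ with $H_i=H-\{v,u_1,\dots,u_{i-1}\}$. The construction continues recursively. Each node corresponds to a self-avoiding walk $\gamma=(x_0,\dots,x_\ell)$ from the root vertex. The \emph{message} of $(H,v)$ is the probability that $v$ is occupied in $H$. The message $p$ of a node and the messages $p_i$ of its children satisfy
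\begin{equation}\label{eq:rec}
\frac{p}{1-p}=\lambda\prod_i(1-p_i).
\end{equation}
For a function $f$, let $I(H,v)=\E_H[f\mid X_v=1]-\E_H[f\mid X_v=0]$. Deleting the $u_i$ one at a time gives
\begin{equation}\label{eq:I}
I(H,v)=\E_{H-N[v]}[f(X\cup v)-f(X)]-\sum_ip_i\,I(H_i,u_i).
\end{equation}
For a node $\gamma$ of depth $\ell\ge1$, with messages $p_1,\dots,p_\ell$ along its walk after the root, put
\[
w(\gamma)=p_1\cdots p_\ell=\sqrt{p_1p_\ell}\,Q(\gamma),\qquad Q(\gamma)=\prod_{j=1}^{\ell-1}\sqrt{p_jp_{j+1}}.
\]
Put $w=1$ at the root. By \eqref{eq:I}, $|\Psi(v,u)|$ is at most the total weight $w$ of the nodes ending at $u$. Applied to Lipschitz functions, \eqref{eq:I} also bounds the optimal coupling distance by $\sum_\gamma w(\gamma)$. These facts are standard; see \cite{CLV23,CF24}.

We need a contraction in $\ell_2$. Such inequalities go back to \cite{SSSY17}, and our proof adapts an AM--GM step in \cite{CJ26}. Missing children have message $0$.

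\begin{lemma}\label{lem:l2}
If \eqref{eq:rec} holds with $d$ children and $\lambda\le\lambda_t$, where $t\ge0$, then
\[
d\,p\sum_ip_i\le\min\bigl\{e^{-t(d-1)/d},\ 1-c(p-1/d)^2\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $q$ be the mean of the $p_i$, so that $p/(1-p)\le\lambda(1-q)^d$. Put $s=t(d-1)/d$. If $d^2q>e^{-s}$, then AM--GM gives
\[
(d^2q-e^{-s})\frac p{1-p}\le\lambda d\Bigl(\frac{d-e^{-s}/d}{d+1}\Bigr)^{d+1}\le e^{-t}\Bigl(1+\frac{s}{d^2-1}\Bigr)^{d+1}\le e^{-s}.
\]
Hence $d^2qp\le e^{-s}$ in all cases. Also $d^2qp\le g(p):=d^2p\bigl(1-(p/((1-p)\lambda_c))^{1/d}\bigr)$. The second bound follows from $g(1/d)=1$, $g'(1/d)=0$ and $g''\le-c$.
\end{proof}

Let $\varphi=\operatorname{artanh}\sqrt p$. In these coordinates the partial derivatives of \eqref{eq:rec} are $-\sqrt{pp_i}$.

\begin{lemma}\label{lem:tree}
Solutions of \eqref{eq:rec} with slack $t\ge0$ have the following properties.
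\begin{enumerate}
\item[(a)] On a tree of maximum degree $\Delta$, every set $\Gamma$ of nodes of depth $\ell\ge1$ satisfies
\[
\sum_{\gamma\in\Gamma}w(\gamma)\le12\,e^{-t(\ell-1)/4}\Bigl(\frac{|\Gamma|}{\Delta d^{\ell-1}}\Bigr)^{1/2}.
\]
In particular, for $0<t\le2$, total influences and the norm of the covariance matrix are at most $C/t$.
\item[(b)] Suppose that two solutions on the $d$-ary tree have the same fugacities, possibly zero, above an antichain $D$ that meets every ray. Then their root values satisfy
\[
|\varphi-\varphi'|^2\le\sum_{z\in D}d^{-|z|}e^{-t|z|/2}|\varphi_z-\varphi'_z|^2 .
\]
\item[(c)] If the first $k$ levels form a complete $d$-ary tree with fugacities in $[\lambda_s,\lambda_c]$, then the root message is within $C(k^{-1/2}+ks)$ of $1/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:l2} gives $\sum_{|\gamma|=\ell}w(\gamma)^2\le\Delta\lambda_c^2(e^{-t/2}/d)^{\ell-1}$. Cauchy--Schwarz and $\Delta\lambda_c\le12$ prove (a). Part (b) follows by induction from the mean value theorem and Lemma~\ref{lem:l2}.

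For (c), first take $s=0$. By monotonicity we may assume that the boundary values are constant. By the second bound of Lemma~\ref{lem:l2}, the $\varphi$-distances $D_j$ to the fixed point satisfy $D_j\ge D_{j+1}+cD_{j+1}^3$. Thus $D_k\le Ck^{-1/2}$. Changing the fugacities adds at most $s$ per level, and the recursion does not expand errors in the maximum norm.
\end{proof}

\subsection{Non-backtracking walks}

Attach infinite trees to $G$ to make it $\Delta$-regular. A \emph{walk} $x_0,x_1,\dots$ is a non-backtracking random walk on the enlarged graph, started from a vertex or from a directed edge $e=(x_0,x_1)$. Let $\zeta$ be the first time it leaves $V$ or repeats a vertex. Define
\[
\pi_L(e)=\Pr\nolimits_e[\,x_0,\dots,x_L\text{ is not an induced path of }G\,].
\]
When a chord appears, the next step repeats a vertex with probability at least $1/d$. Thus on $\{j<\zeta\}$ we have $\pi_L(x_{j-1},x_j)\le d\Pr[\zeta\le j+L\mid x_0,\dots,x_j]$. Summing over $j$ gives
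\begin{equation}\label{eq:hazard}
\E\sum_{1\le j<\zeta}\pi_L(x_{j-1},x_j)\le dL.
\end{equation}

\subsection{Mixing via localization}

We recall the localization process of \cite{CFYZ21,CE22}. Draw $X\sim\mu_{G,\delta}$ and reveal each occupied vertex at an independent exponential time of rate one. Let $A_t$ be the set revealed by time $t$; its elements are called \emph{pins}. Given the history, $X\setminus A_t$ has law $\mu_{H_t,\delta+t}$, where $H_t=G-N[A_t]$.

A subscript $t$ denotes conditioning on this history. A vertex $u\in H_t$ is revealed at rate $p_t(u)=\E_tX_u$, and this changes $\E_tf$ by $\Cov_t(f,X_u)/p_t(u)$. Hence, for $t\le t'$,
\begin{equation}\label{eq:cov}
\Cov_t(f,g)=\E_t\Cov_{t'}(f,g)+\int_t^{t'}\E_t\sum_{u\in H_r}\frac{\Cov_r(f,X_u)\Cov_r(g,X_u)}{p_r(u)}\,dr.
\end{equation}
For a given function $f$ we write
\[
b_t(v)=\Cov_t(f,X_v),\qquad\norm{b_t}^2=\E\sum_vb_t(v)^2.
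\]

We run the Glauber dynamics in continuous time. Occupied vertices are removed at rate one, and unblocked vertices are added at rate $\lambda$. Its Dirichlet form is $\cE(f)=\sum_v\E[X_v(f(X)-f(X\setminus v))^2]$. The following proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:crude}
There is $\rho=\rho(\Delta)\ge1$ such that $\mu_{H,t}$ satisfies
\begin{enumerate}
\item[(a)] $\Ent(f^2)\le Ct^{-\rho}\cE(f)$, and hence $\Var f\le Ct^{-\rho}\cE(f)$, for $0<t\le1$;
\item[(b)] $\Var|X|\le Cn\log n$ for $0\le t\le1$.
\end{enumerate}
\end{proposition}

The Dirichlet forms of the conditional models average to at most $\cE(f)$. So for $\delta+t\le1$,
\begin{equation}\label{eq:crude}
\E\Var_tf\le Ct^{-\rho}\cE(f),\qquad\norm{b_t}^2\le Ct^{-\rho-1}\cE(f).
\end{equation}

\section{The Sampler}

Let $\eta=n^{-\kappa}$ and $k_0=\lceil a_0\log_d(1/\eta)\rceil$, for constants $a_0$ and $\kappa$ chosen below. A vertex set $F$ of a graph $H$ is \emph{tree-like} if $H[F]$ is a tree and every other vertex has at most one neighbor in $F$. A \emph{round} for $\mu_{G,\delta}$ updates an independent set $X$ as follows.

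\begin{enumerate}
\item Put each vertex of $X$ into $A$ independently with probability $1-e^{-\eta}$. Let $H=G-N[A]$, $Y=X\setminus A$ and $\nu=\mu_{H,\delta+\eta}$.
\item Start with $\tilde p_{u\to z}=1/d$ on all directed edges of $G$, and make $k_0$ parallel updates. An update sets $\tilde p_{u\to z}=1$ if $u\in A$. Otherwise it applies \eqref{eq:rec}, with fugacity $\lambda_{\delta+\eta}$, to the messages $\tilde p_{y\to u}$ with $y\ne z$.
\item For one unit of time, let each $v\in H$ attempt the following \emph{cluster move} at rate one. Draw a cap in $\{1,\dots,n\}$ that is at least $k$ with probability $1/k$. Grow a set $F\subseteq H$ from $v$ by processing each of its members $z$:
\begin{itemize}
\item if $z\notin Y$, all its neighbors in $Y$ join $F$;
\item if $z\in Y$, each neighbor $u$ other than its parent joins $F$ with probability $\tilde p_{u\to z}$.
\end{itemize}
Abort as soon as $|F|$ exceeds the cap, and abort if $F$ is not tree-like. Otherwise move to $Y'=Y\triangle F$ with probability
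\[
\min\Bigl\{1,\frac{\nu(Y')\Pi_v(Y',F)}{\nu(Y)\Pi_v(Y,F)}\Bigr\},
\]
where $\Pi_v(Y,F)$ is the probability of the coin tosses that produce $F$ from $Y$.
\item Return $A\cup Y$.
\end{enumerate}

The set $Y'$ is independent, and $F$ can be grown from $v$ in $Y'$. So cluster moves are reversible for $\nu$, and a round is reversible for $\mu_{G,\delta}$. A round has expected cost $O(n\log n)$. Let $\cL_\delta$ generate the Glauber dynamics together with rounds at rate one, and let $\cD\ge\cE$ be its Dirichlet form.

\begin{theorem}\label{thm:poincare}
One can choose $a_0$, $\kappa$ and a positive power $\delta_0$ of $\eta$, with $\delta_0^{-\rho}\le n^{1/4}$, so that the following holds. For $0\le\delta\le\delta_0$, $\sigma=\max\{\delta,n^{-1/2}\}$ and $|f|\le1$,
\[
\Var_{\mu_{G,\delta}}f\le\frac{\eta^{1/200}}{\sigma}\,\cD(f)+\negl .
\]
\end{theorem}

Theorem~\ref{thm:main} follows by annealing.

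\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:crude}(a), the Glauber dynamics samples $\mu_{G,\delta_0}$ within error $n^{-10}$ at cost $\tilde O(n^{5/4})$. Now lower $\delta$ from $\delta_0$ to $0$ in equal steps of size $s=\Theta(1/(\sqrt n\log n))$. At each new value, run $\cL_\delta$ for time $\eta^{1/200}\sigma^{-1}\log^2n$.

Let $g$ be the density of $\mu_{G,\delta+s}$ with respect to $\mu_{G,\delta}$, and let $Z_\delta$ be the partition function. By Proposition~\ref{prop:crude}(b), $\E g^2=Z_{\delta+2s}Z_\delta/Z_{\delta+s}^2\le2$. Truncating $g$ at $n^{11}$ therefore changes it by at most $2n^{-11}$ in $L^1$. The semigroup preserves this bound on the truncated function, so Theorem~\ref{thm:poincare} reduces its variance to $\negl$ in the allotted time. Each of the at most $n$ stages thus adds $O(n^{-11})$ to the error.

The sum of $1/\sigma$ over all stages is $O(\sqrt n\log^2n)$. The total expected cost is $\tilde O(n^{5/4}+n^{3/2-\kappa/200})$.
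\end{proof}

We derive Theorem~\ref{thm:poincare} from two propositions. For $a\ge1$, call a directed edge $e$ \emph{$a$-clear} if $\pi_{\lceil\eta^{-a}\rceil}(e)\le\eta^a$. Let $U_a$ be the set of vertices of $G$ with an incoming edge, in the enlarged graph, that is not $a$-clear. This set is used only in the analysis. In both propositions $\kappa\in(0,1/2)$ is any fixed number and $|f|\le1$.

\begin{proposition}[Propagation]\label{prop:prop}
Fix $\eps>0$. If $\delta\le n^{-\eps}$ and $n^{-1/2}\le t\le t'\le n^{-\eps}$, then
\[
\norm{b_t}\le n^{2\eps}\,\frac{t'}t\,\norm{b_{t'}}+\negl .
\]
If also $t'=\eta$ and $t\le\eta^{14a}$, then $\norm{b_{t'}}$ can be replaced by $\norm{\one_{V\setminus U_a}b_\eta}+\eta^{1/300}\norm{b_\eta}$.
\end{proposition}

\begin{proposition}[Cluster moves]\label{prop:cluster}
There are $a_0$ and $a$, depending only on $\Delta$, such that for $\delta\le\eta^a$,
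\[
\norm{\one_{V\setminus U_a}b_\eta}^2\le C\eta^{-1}\cD(f)+\negl .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Take $a_0$ and $a$ from Proposition~\ref{prop:cluster}. Put $t_*=\eta^{14a}$ and $\delta_0=\eta t_*^\rho$, and choose $\kappa$ so small that $\delta_0^{-\rho}\le n^{1/4}$. Let $\eps<\kappa$. We omit additive terms $\negl$.

The first part of Proposition~\ref{prop:prop}, with $t'=n^{-\eps}$, and \eqref{eq:crude} give $\norm{b_\eta}^2\le Cn^{(3+\rho)\eps}\eta^{-2}\cE(f)$. Its second part and Proposition~\ref{prop:cluster} then give
\[
\norm{b_t}^2\le Cn^{(7+\rho)\eps}\eta^{1/150}t^{-2}\cD(f)\qquad(\sigma\le t\le t_*).
\]
By Lemma~\ref{lem:tree}(a) and Theorem~\ref{thm:SI}, all conditional covariance matrices have norm at most $C/\sigma$. So \eqref{eq:cov} and Gr\"onwall's inequality give $\Var f\le C\,\E\Var_\sigma f$. By \eqref{eq:cov} and \eqref{eq:crude},
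\[
\Var f\le C\int_\sigma^{t_*}\norm{b_t}^2dt+Ct_*^{-\rho}\cE(f)\le\frac{C}{\sigma}\bigl(n^{(7+\rho)\eps}\eta^{1/150}+\eta\bigr)\cD(f).
\]
Choosing $\eps$ small enough in terms of $\kappa$ and $\rho$ completes the proof.
\end{proof}

\section{A Birthday Paradox for Chords}

Fix a directed edge $e$ and an integer $L\ge1$. A \emph{fork at time $j$} is a pair of walks $y,y'$ from $e$ that agree up to time $j$, take a uniformly random pair of distinct next steps, and then continue independently. The fork is \emph{open} if its three arms, up to time $2L$, form an induced subtree of $G$ with no vertex repeated.

\begin{lemma}\label{lem:fork}
Let $\pi=\pi_{4L}(e)$.
\begin{enumerate}
\item[(a)] $\sum_{j=1}^L\Pr[\text{the fork at time $j$ is not open}]\le6L\pi$.
\item[(b)] For $S\subseteq V$, the expected number of times $2\le i\le L+1$ with $x_i\in S$ is at most $2\sqrt{|S|/(d-1)}+24L\pi$.
\end{enumerate}
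\end{lemma}

\begin{proof}
(a) Forks in which $y$ or $y'$ is not an induced path contribute at most $2L\pi$. In any other fork that is not open, some $y'_{j+r}$ is adjacent to some $y_{j+s}$ with $r,s\ge1$. (If the two branches share a vertex, such an adjacency occurs earlier on $y'$.) Choose $r$ minimal, and then $s$ minimal. The walk
\[
y_0,\dots,y_j,\ y'_{j+1},\dots,y'_{j+r},\ y_{j+s},y_{j+s-1},\dots,y_{j+1}
\]
is an induced path until its last vertex, whose only chord goes to $y_j$.

Distinct walks of this kind describe disjoint events, of total probability at most $\pi$. Each determines $j$ and leaves at most $2L$ choices for $r$. The corresponding initial part of the fork has $d/(d-1)\le2$ times the probability of the walk. So these forks contribute at most $4L\pi$.

(b) We count last intersections, as is customary for random walks \cite{Law91}. Let $m(z)$ be the expected number of visits to $z$ at times $2,\dots,L+1$. Let $g(y,j,z)$ be the probability that the fork at time $j$ is open, given $y$ and $y'_{j+1}=z$.

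Take a walk $x$ from $e$ that is independent of $y=(y_0,\dots,y_{2L})$. Count the pairs $(i,j)$, with $2\le i\le L+1$ and $1\le j\le L$, such that $y_j$ is the only neighbor of $x_i$ on $y$ and none of $x_{i+1},\dots,x_{L+1}$ has a neighbor on $y$. There is at most one such pair. Given $x_i=z$ and the past of $x$, its continuation is within total variation distance $1/d\le1/2$ of the continuation of $y'$ from $z$. Hence
\[
1\ge(d-1)\sum_{j=1}^L\E\Bigl[m(y'_{j+1})\bigl(g(y,j,y'_{j+1})-\tfrac12\bigr)_+\Bigr].
\]
Let $m'(z)=\sum_j\Pr[y'_{j+1}=z,\ g\ge3/4]$. Since $y'$ is itself a walk, $m'\le m$. Thus $\sum_zm'(z)^2\le4/(d-1)$. By (a) and Markov's inequality, $\sum_z(m-m')(z)\le24L\pi$. Cauchy--Schwarz on $S$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SI}]
It suffices to bound $\sum_\gamma w(\gamma)$ on every graph with at most $n$ vertices. Apply Lemma~\ref{lem:fork}(b) with $S=V$ and $L=\lceil4\sqrt{n/(d-1)}\rceil$. It gives $L(1-\pi)\le L/2+24L\pi$. So $\pi_{4L}(e)\ge1/50$ for every $e$.

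Build the self-avoiding walk tree with an independent uniform ordering at each node. A walk with a chord from $x_s$ to a later vertex $x_{s'}$ is a node only if $x_{s+1}$ precedes $x_{s'}$ in the ordering at step $s$. Splitting the walk into blocks of $4L$ steps, we see that the expected number of nodes of depth $\ell$ is at most $\Delta d^{\ell-1}0.99^{\lfloor\ell/4L\rfloor}$. By Lemma~\ref{lem:tree}(a) and Jensen's inequality, some choice of orderings has
\[
\sum_\gamma w(\gamma)\le1+12\sum_{\ell\ge1}0.99^{\lfloor\ell/4L\rfloor/2}=O(L).\qedhere
\]
\end{proof}

The sampler needs two more consequences.

\begin{lemma}\label{lem:occ}
From any starting vertex or edge:
\begin{enumerate}
\item[(a)] the expected number of visits to $S$ before time $\min\{\zeta,\ell\}$ is at most $C(1+\ell^{1/2}|S|^{1/4})$;
\item[(b)] the expected number of visits to $U_a$ before time $\zeta$ is at most $\eta^{-5a}$.
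\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:fork}(b) from each edge $(x_{j-1},x_j)$ with $j<\min\{\zeta,\ell\}$. Every visit after time $L$ is counted $L$ times. By \eqref{eq:hazard}, the expectation is at most $C(L+\ell\sqrt{|S|}/L)$. Now optimize $L$.

(b) Let $\tau=\lceil\eta^{-a}\rceil$ and $k=\lceil\log_d\tau\rceil+2$. For $j>k$, put $e_j=(x_{j-k-1},x_{j-k})$. Consider a fresh walk started from an edge $e$ into $x_j$. It retraces the path back through $e_j$ with probability at most $d^{-k}$. Otherwise it lies in a fork from $e_j$ in which at most $k+1$ steps of one branch are prescribed. By Lemma~\ref{lem:fork}(a) with $L=2\tau$,
\[
\pi_\tau(e)\le d^{-k}+Cd^k\tau\,\pi_{8\tau}(e_j).
\]
So $x_j\in U_a$ implies $\pi_{8\tau}(e_j)\ge c\eta^{3a}$. By \eqref{eq:hazard}, the expected number of such times is at most $k+1+C\eta^{-4a}$.
\end{proof}

\section{Propagation of Covariances}

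In this section we prove Proposition~\ref{prop:prop}. Let $M_r(v,u)=\Cov_r(X_v,X_u)/p_r(u)$ for $u,v\in H_r$, and let all other entries be zero. Let $K_r=|M_r|$ entrywise. Its row and column sums are always at most $C/r$. The next lemma shows that the constant is typically close to one, in a weighted norm.

\begin{lemma}\label{lem:step}
Fix $\eps>0$, and let $\delta,t'\le n^{-\eps}$. There is a weight $\chi:V\to[1,C]$, determined by $A_{t'}$, with the following property. For each $r\in[n^{-1/2},t']$ there is a deterministic law on lengths $\ell$, with atoms at most $Cr$. Let $P_rh(v)=\E_v[h(x_\ell)\one_{\ell<\zeta}]$, where $\ell$ has this law and is independent of the walk. Then for each fixed $h:V\to[0,1]$, with high probability,
\[
r\,\chi^{-1}K_r(\chi h)\le(1+\eps)\sqrt{P_r(h^2)}+(t')^{1/100}\qquad\text{on all of }V.
\]
The same holds for the transpose of $K_r$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:prop}]
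Iterating \eqref{eq:cov} with $g=X_v$ gives
\begin{equation}\label{eq:dyson}
b_t=\sum_{k\ge0}\int_{t<r_1<\dots<r_k<t'}\E_t\bigl[M_{r_1}\cdots M_{r_k}b_{t'}\bigr]\,dr_1\cdots dr_k .
\end{equation}
By the worst-case bound $C/r$, terms with $k>\log^2n$ contribute $\negl$. For the same reason, we may discard an event of probability $\negl$ for each fixed $(r_1,\dots,r_k)$.

Put $W=K_{r_1}\cdots K_{r_k}$ and $\Lambda=\prod_i\bigl((1+2\eps)/r_i\bigr)$. By Lemma~\ref{lem:step} with $h=1$, the row and column sums of $W$ are at most $C\Lambda$. Hence so is its operator norm. Integrating $\Lambda$ and summing over $k$ gives $(t'/t)^{1+2\eps}$. This proves the first claim.

For the second claim, write $U=U_a$. Apply Lemma~\ref{lem:step} to the deterministic functions $h_k=\one_U$ and $h_{i-1}=(P_{r_i}(h_i^2))^{1/2}$. This gives
\[
W\one_U\le C\Lambda\,(h_0+k\eta^{1/100}),\qquad h_0^2=P_{r_1}\cdots P_{r_k}\one_U .
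\]
Here $h_0^2$ is the probability that $k$ consecutive walks are each self-avoiding in $G$ and that the last ends in $U$.

Suppose $k\ge1$. Lift these walks to the $\Delta$-regular tree, and let $D$ be the distance between the start and the end. By symmetry, given $D$, the geodesic between them is a uniform non-backtracking walk. We can write $D=\ell_1+D'-2\min\{J,\ell_1,D'\}$. Here $\ell_1$ is the first length, $D'$ is the displacement of the other walks, and $\Pr[J\ge i]=1/(\Delta d^{i-1})$ for $i\ge1$; these three variables are independent. The expression is at most two-to-one in $\ell_1$, so the atoms of $D$ are at most $Cr_1$.

On our event, the geodesic projects to a concatenation of at most $k$ self-avoiding paths in $G$. Cut a walk greedily into self-avoiding pieces. By Lemma~\ref{lem:occ}(b), its first $k$ pieces visit $U$ at most $k\eta^{-5a}$ times in expectation. Therefore
\[
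h_0^2\le Ck\,r_1\eta^{-5a}.
\]
If $r_1\le\sqrt t\le\eta^{7a}$, this is at most $\eta$. By the Schur test, the restriction of $W$ to the columns in $U$ then has norm at most $\Lambda\eta^{1/300}$. The remaining terms of \eqref{eq:dyson} have no $r_i$ below $\sqrt t$. Their total weight is $(\eta/\sqrt t)^{1+2\eps}\le\sqrt t\,(\eta/t)^{1+2\eps}$. Splitting $b_\eta$ into its parts on $U$ and on $V\setminus U$ proves the claim.
\end{proof}

\subsection{The effect of one pin}

Consider the infinite $d$-ary tree at fugacity $\lambda_c$ with one pin at depth $R$, so that the parent of the pin is deleted. Call the path from the root to the pin the \emph{spine}. Children that leave the spine above the deleted vertex are \emph{exits}, and they have message $1/d$. For an exit, let $Q^\circ$ be the product of $\sqrt{pp'}$ over the edges from the root to it, where $p,p'$ are the messages at the ends of the edge. Let $m_R$ be the sum of $Q^\circ$ over all exits.

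\begin{lemma}\label{lem:pin}
As $R\to\infty$, we have $d^R(1-m_R^2)\to(d+1)^2/d$.
\end{lemma}

\begin{proof}
Let $q_k$ be the message $k$ levels above the pin, and put $y=-1/d$. We have $q_1=0$ and $q_{k+1}/(1-q_{k+1})=d(1-q_k)/(d-1)^2$. By induction,
\[
dq_k=\frac{1-y^{k-1}}{1-y^{k+1}}.
\]
The numbers $s_k=\sqrt{dq_k}\,m_k$ satisfy $s_1=0$ and $s_{k+1}=q_{k+1}(d-1+s_k)$. Put $u_k=d^k(s_k-1)(1-y^k)(1-y^{k+1})$. Then
\[
u_1=-\frac{(d^2-1)(d+1)}{d^2},\qquad u_{k+1}=u_k-\frac{d^2-1}{d}\bigl((-1)^k+d^{-k-1}\bigr).
\]
Summing gives
\[
d^R(s_R-1)=-\frac{(d+1)^2}{2d}+(-1)^R\,\frac{d^2-1}{2d}+o(1).
\]
Also $d^R(dq_R-1)=(-1)^R(d^2-1)/d+o(1)$. The oscillating terms cancel in $m_R^2=s_R^2/(dq_R)$.
\end{proof}

Pins have density about $r/(d+1)$ at time $r$. So the lemma predicts a damping rate $r(d+1)/d$ for squared influences. Lemma~\ref{lem:l2} supplies a further $r(d-1)/d$. The total is $2r$, which leads to the constant one in Lemma~\ref{lem:step}.

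\subsection{Proof of Lemma~\ref{lem:step}}

We choose large constants $T,R,N,R'$ in this order, with $R'\ge3R$. A quantity is \emph{small} if these choices make it less than any prescribed positive number for large $n$. A vertex is \emph{regular} if its ball of radius $R'$ is a tree whose vertices have degree $\Delta$ in $G$, and no vertex of $A_{t'}$ is within distance $R'+1$. Let $\chi$ be $1$ on regular vertices and a large constant depending on $\Delta$ elsewhere. By a union bound we may fix the row $v$.

\paragraph{Step 1: endpoints.}
Call a time $j>R'$ \emph{plain} if the ball of radius $R'$ around $x_j$ is a tree of degree-$\Delta$ vertices and contains none of $x_0,\dots,x_{j-R'-1}$. If $j>R'$ is not plain, then some continuation from time $j-R'$ reaches time $\zeta$ within $5R'$ steps: it leaves $V$, goes around a cycle, or hits an earlier vertex. As in \eqref{eq:hazard}, the expected number of non-plain times before $\zeta$ is therefore at most $C$.

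By Lemma~\ref{lem:tree}(a), nodes deeper than $L=r^{-1}\log^2n$ contribute $\negl$. Given $X$, the pins are independent. A self-avoiding walk spends at most $C$ steps near any one vertex. So by a Chernoff bound, with high probability the expected number of times before $\min\{\zeta,L\}$ spent within distance $R'+1$ of $A_{t'}$ is at most $Ct'L$. By Lemma~\ref{lem:tree}(a) and Cauchy--Schwarz, the nodes that end at such a time or at a non-plain time contribute at most $CL\sqrt{t'}$. This fits in the error term.

Every other node ends at a regular vertex $u$. By Lemma~\ref{lem:tree}(c), its message is close to $1/d$, and $p_r(u)$ is close to $1/\Delta$. The same holds at the start if $v$ is regular. Now $K_r(v,u)$ and $K_r(u,v)$ equal $|\Psi(v,u)|$ times $p_r(v)(1-p_r(v))/p_r(u)$ and $1-p_r(v)$, respectively. In both cases such a node $\gamma$ contributes at most $(1+\text{small})\chi(v)Q(\gamma)h(u)/\Delta$.

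It is thus enough to prove that, with high probability, for every $\ell\ge1$,
\begin{equation}\label{eq:level}
\frac1\Delta\sum_{|\gamma|=\ell}Q(\gamma)h(x_\ell)\le(1+\text{small})\,\alpha_\ell\sqrt{\E_v[h(x_\ell)^2\one_{\ell<\zeta}]}+Cr^{1/80}\one_{\ell\le T/r}.
\end{equation}
Here $\alpha_\ell=e^{-r\ell}$ for $\ell\le T/r$, and $\alpha_\ell=e^{-r\ell/4}$ otherwise. Indeed $r\sum_\ell\alpha_\ell$ is close to one, so we can take the law of $\ell$ proportional to $\alpha_\ell$ and apply Jensen's inequality. For $\ell>T/r$, \eqref{eq:level} follows from Lemma~\ref{lem:l2} and Cauchy--Schwarz. From now on, fix $\ell\le T/r$.

\paragraph{Step 2: a weight that records the pins.}
Call a vertex \emph{light} if the walk from $v$ visits it before time $\min\{\zeta,\ell\}$ with probability at most $r^{1/10}$. At most $Tr^{-11/10}$ vertices are not light. A time $j\le\ell-R$ is \emph{usable} if it is plain and $x_j$ is light. By Lemma~\ref{lem:occ}(a), the expected number of unusable times before $\min\{\zeta,\ell\}$ is at most $Cr^{-31/40}$. Hence
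\begin{equation}\label{eq:usable}
\Pr\nolimits_v[\ell<\zeta\text{ and more than }r^{-7/8}\text{ times are unusable}]\le Cr^{1/10}.
\end{equation}
The \emph{candidates} of a usable time $j$ are the $d^R$ vertices that the walk could occupy at time $j+R$. By plainness, no vertex is a candidate for two times. The time $j$ is \emph{marked} if exactly one vertex of $A_r$ is within distance $R'+1$ of $x_j$, and that vertex is a candidate of $j$. Marked times are more than $R$ apart.

In the tree of Lemma~\ref{lem:pin}, give a walk that leaves the spine through an exit of depth $i$ the weight
\[
\Theta=(1+d^{-2R})\,m_R\,d^iQ^\circ .
\]
Put $\Theta=0$ if the walk reaches the deleted vertex. Then
\begin{equation}\label{eq:Theta}
\E\Theta=(1+d^{-2R})m_R^2,\qquad\sum_{\text{exits}}\frac{d^i(Q^\circ)^2}{\Theta}=\frac1{1+d^{-2R}} .
\end{equation}
For a self-avoiding walk $\gamma$, let $\theta(\gamma)$ be the product of these weights over its first $N$ marked times. It is bounded by a constant.

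At a marked node of the self-avoiding walk tree of $H_r$, each exit has a complete subtree of depth at least $R'-R-1$. By Lemma~\ref{lem:tree}(c), the second sum in \eqref{eq:Theta} stays below $e^{-rR}$ when the actual messages are used in its numerators. Apply this at the first $N$ marked nodes of each walk, and apply Lemma~\ref{lem:l2} at all steps outside these blocks. Induction over the tree gives
\[
\sum_{|\gamma|=\ell}\frac{d^{\ell-1}Q(\gamma)^2}{\theta(\gamma)}\le\Delta\,e^{-r(\ell-1)(d-1)/d}.
\]
By Cauchy--Schwarz, the left side of \eqref{eq:level} is at most
\begin{equation}\label{eq:Phi}
e^{-r(\ell-1)(d-1)/(2d)}\sqrt\Phi,\qquad\text{where }\Phi=\E_v[\theta\,h(x_\ell)^2\one_{\ell<\zeta}].
\end{equation}

\paragraph{Step 3: the mean of the weight.}
Fix a self-avoiding walk with at most $r^{-7/8}$ unusable times. For a candidate $y$, let $\Theta_y$ be the weight that a pin at $y$ would give. Then $\theta$ equals the product of $\Theta_y$ over the pinned candidates, except in two cases. The first is that two pins are near the same vertex of the walk, which has probability $O(r^2\ell)=o(1)$ given $X$. The second is that more than $N$ candidates are pinned. This case contributes at most $(Td^R\max\{1,\max\Theta\})^N/N!$ to the mean, which is small. Thus
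\[
\E[\theta\mid X]\le\exp\Bigl((1-e^{-r})\sum_yX_y(\Theta_y-1)\Bigr)+\text{small}.
\]
Each candidate is the center of a regular tree of radius $R'-R$. Its occupation probability is therefore close to $1/\Delta$ under any conditioning outside this ball. Split the candidates into $C$ classes of mutually distant vertices, and apply Azuma's inequality in each class. Except with probability $e^{-c/r}$, replacing every $X_y$ by $1/\Delta$ changes the exponent by a small amount.

By symmetry, the sum of $\Theta_y-1$ over the candidates of one time is $d^R(\E\Theta-1)$. By \eqref{eq:Theta} and Lemma~\ref{lem:pin}, this is $-(d+1)^2/d$ up to a small error. Since $r\ell\le T$, we conclude that
\[
\E[\theta\mid X]\le(1+\text{small})\,e^{-r\ell(d+1)/d}
\]
except with probability $e^{-c/r}$. Now average over the walk, using Markov's inequality and \eqref{eq:usable}. With high probability,
\[
\E[\Phi\mid X]\le(1+\text{small})\,e^{-r\ell(d+1)/d}\,\E_v[h(x_\ell)^2\one_{\ell<\zeta}]+Cr^{1/10}.
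\]

\paragraph{Step 4: concentration.}
Adding or removing a pin $y$ changes $\theta$ only on walks that visit a light vertex near $y$. So $\Phi$ has bounded differences $c_y\le Cr^{1/10}$ with $\sum_yc_y\le C/r$. Given $X$, the pins are independent and each has probability at most $r$. The martingale that exposes them has variance at most $r\sum_yc_y^2\le Cr^{1/10}$. By Freedman's inequality, $\Phi\le\E[\Phi\mid X]+r^{1/40}$ with high probability. Substituting into \eqref{eq:Phi} proves \eqref{eq:level}.\qed

\section{Cluster Moves}

In this section we prove Proposition~\ref{prop:cluster}. Write $A=A_\eta$, $H=H_\eta$ and $\nu=\mu_{H,\delta+\eta}$, and fix $B=2\rho+10$.

\subsection{Accuracy of the messages}

Correlations in $\nu$ can extend to distance $1/\eta$, far beyond $k_0$. The messages are nevertheless accurate, because the effect of distant pins is a martingale with small increments.

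\begin{lemma}\label{lem:bp}
There are $a_0$ and $a_1$ such that, for $\delta\le\eta^{a_1}$, the following holds with high probability. For every $a_1$-clear edge $(z,u)$ of $H$, the message $\tilde p_{u\to z}$ is within $\eta^{B}$ of the occupation probability of $u$ in $\mu_{H-z,\delta+\eta}$.
\end{lemma}

\begin{proof}
Fix the edge. On the event $z\in H$ we have $\Pr[X_z=0\mid A]\ge c$. We may therefore condition on $X_z=0$ and work in $G-z$.

Put $s=\eta^{5B}$ and $L=\lceil s^{-2}\rceil$. Choose $a_0$ so that $d^{1-k_0}\le s^{40}/2$. By Lemma~\ref{lem:fork}(a), we can then choose $a_1\ge5B$ so that two independent walks from $(z,u)$ form an induced tree up to depth $L$, except with probability less than $d^{-3k_0}$. Depth is measured from $u$. This has three consequences.
\begin{itemize}
\item The vertices at depth at most $k_0$ form a complete $d$-ary tree. Let $S$ consist of those at depth less than $k_0$.
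\item A walk visits $N[S]$ at a depth in $(k_0,L]$ with probability at most $d^{-k_0}$.
\item At each depth in $[k_0-1,L]$, a walk is at a given vertex with probability at most $s^{20}$. Indeed, the square of this probability is at most the chance that two independent walks coincide there.
\end{itemize}

First reveal $A_\eta\cap S$ and $A_s\setminus S$, and let $m$ be the resulting conditional probability that $u$ is occupied. Suppose that $u$ has not been deleted. Compare its self-avoiding walk tree with the complete tree of depth $k_0+\lceil s^{-1/2}\rceil$ that carries only the pins in $S$. The latter has fugacity $\lambda_{\delta+\eta}$ on its first $k_0$ levels and $\lambda_{\delta+s}$ below.

The two trees agree until the walk stops being induced, returns to $N[S]$, or enters $N[A_s\setminus S]$. The first two events have probability at most $s$. The probability of the third is bounded by a sum over pins, with mean $O(s^{1/2})$ and terms at most $s$. By a Chernoff bound given $X$, it is $O(s^{1/2})$ with high probability. In the complete tree, the messages at depth $k_0$ are within $Cs^{1/4}$ of $1/d$, by Lemma~\ref{lem:tree}(c). So Lemma~\ref{lem:tree}(b) gives $|m-\tilde p_{u\to z}|\le Cs^{1/4}$.

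Now reveal the pins outside $S$ from time $s$ to time $\eta$. The conditional occupation probability of $u$ is a martingale that starts at $m$, and the conditional model always has slack $s$. By Lemma~\ref{lem:tree}(a), we have $|\Psi(u,y)|\le Cs^{-1}s^{10}$ for $y\notin S$, and $\sum_y|\Psi(u,y)|\le C/s$. So the jumps are at most $Cs^9$, and the predictable quadratic variation is at most $Cs^8$. By Freedman's inequality, the martingale moves by at most $s$ with high probability. A union bound over the edges completes the proof.
\end{proof}

\subsection{Comparison with disagreement clusters}

Fix $A$ satisfying the conclusion of Lemma~\ref{lem:bp}. Let $Y,Z$ be independent samples from $\nu$. Let $F_v$ be the component of $v$ in $Y\triangle Z$, which is empty if $Y_v=Z_v$. A set $F\ni v$ is \emph{good} for $v$ if it is tree-like, $|F|\le\eta^{-3}$, and
\[
\nu\bigl(Z\cap N[F]=F\setminus y\bigr)\le2\,\Pi_v(y,F)
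\]
whenever $y\cap N[F]$ is one of the two color classes of $F$. A nonempty set that is not good is \emph{bad}.

\begin{lemma}\label{lem:good}
If $a\ge a_1$ is large enough, then every $v\in H\setminus U_a$ satisfies
\[
\Pr[F_v\text{ is bad}]\le C\eta^{B-3},\qquad\E\bigl[|F_v|\,\one_{F_v\text{ is good}}\bigr]\le C/\eta .
\]
\end{lemma}

\begin{proof}
By Brouwer's theorem, \eqref{eq:rec} has a solution $\bar p$ on the directed edges of $H$ at fugacity $\lambda_{\delta+\eta}$. On the tree of non-backtracking walks from $v$ in $H$, keep each child $u$ of $z$ independently with probability $\bar p_{u\to z}$. Let $\cC$ be the cluster of the root. By Lemma~\ref{lem:tree}(a), the cluster below any node has mean size at most $C/\eta$. The tree-graph bound \cite{AN84}, obtained by summing over the subtrees spanned by $k$ nodes, gives $\E|\cC|^k\le C_k\eta^{-(2k-1)}$. Hence $\Pr[|\cC|>\eta^{-3}]\le\eta^B$.

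Call a node \emph{tested} if its parent is in $\cC$. Let $L=\lceil\eta^{-a_1}\rceil$. For a tested node $\gamma$, extend its walk by $L$ random steps. Let $\beta(\gamma)$ be the probability that the extension is not an induced path, or fails to form an induced tree with some tested node that is not a descendant of $\gamma$. Here we consider only nodes of depth at most $\eta^{-3}$.

Fix the depths of two nodes and of their last common ancestor. The probability that both are tested is at most $C$ times the product of $\bar p$ over the three arms. As in Lemma~\ref{lem:tree}(a), Cauchy--Schwarz bounds their contribution by $C$ times the square root of the probability that a fork is not open. Since $\Delta\ge3$, each such fork starts from an edge into $v$, and that edge is $a$-clear. Lemma~\ref{lem:fork}(a) gives
\[
\E\sum_\gamma\beta(\gamma)\le C\eta^{-9}\sqrt{L\eta^a}.
\]
So for large $a$, with probability at least $1-2\eta^B$, we have $|\cC|\le\eta^{-3}$ and $\beta(\gamma)\le\eta^{a_1}$ for every tested $\gamma$. Such a cluster projects injectively onto a tree-like set $F$, and the last edge of each tested node is $a_1$-clear.

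Fix such an $F$. Condition on one of the two ways in which $Y_v\ne Z_v$, and reveal the event $F_v=F$ in breadth-first order. To test a child $u$ of $z$, we ask whether $u$ is occupied in the sample in which $z$ is vacant. The conditional probability is the occupation probability of $u$ in $H-S$, for a set $S\ni z$ that consists of $v$ and of tested vertices outside the subtree of $u$. By Lemma~\ref{lem:tree}(b), it is within $C\eta^{a_1/2}\le\eta^B$ of $\bar p_{u\to z}$. The same holds with $S=\{z\}$, so Lemma~\ref{lem:bp} gives $|\tilde p_{u\to z}-\bar p_{u\to z}|\le2\eta^B$.

There are at most $\Delta\eta^{-3}$ tests, and their probabilities lie in $[c,1-c]$. So replacing the true probabilities by $\bar p$ or $\tilde p$ changes any product of them by a factor $1+O(\eta^{B-3})$. Hence $F$ is good, and the conditional probability that $F_v=F$ is $(1+O(\eta^{B-3}))\Pr[\cC=F]$. Summing over these sets $F$ proves both claims.
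\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Sets $A$ for which Lemma~\ref{lem:bp} fails contribute $\negl$. Fix any other $A$, and let $\cD_A$ be the Dirichlet form of the cluster moves. For a function $g$ and $v\in H\setminus U_a$, write
\[
\Cov_\nu(g,Y_v)=\E[g(Y)(Y_v-Z_v)]=\alpha_v+\beta_v,
\]
where $\alpha_v$ and $\beta_v$ are the contributions of good and bad $F_v$.

Swapping $Y$ and $Z$ on $F_v$ preserves their joint law. By Cauchy--Schwarz,
\[
\alpha_v^2\le\E\bigl[|F_v|\one_{\rm good}\bigr]\cdot\E\Bigl[\frac{(g(Y)-g(Y\triangle F_v))^2}{|F_v|}\one_{\rm good}\Bigr].
\]
For good $F$ and $y'=y\triangle F$, the same symmetry gives
\[
\Pr[Y=y,F_v=F]\le2\min\{\nu(y)\Pi_v(y,F),\ \nu(y')\Pi_v(y',F)\}.
\]
This minimum, divided by $|F|$, is the stationary rate of the cluster move. So Lemma~\ref{lem:good} gives $\sum_v\alpha_v^2\le C\eta^{-1}\cD_A(g)$.

Next take a unit vector $\xi$ supported on $H\setminus U_a$, and put $\Xi=\sum_v\xi_v(Y_v-Z_v)\one_{F_v\text{ is bad}}$. It has mean zero. Changing one spin affects the $v$th term only if the spin is at $v$, or is in or next to a cluster $F_v$ that has size at most $\eta^{-3}$ before or after the change. Hence one change affects at most $C\eta^{-3}$ terms. Each term is affected by at most $C\eta^{-3}$ changes, since it is determined by exploring that many vertices. An affected term has $F_v$ bad before or after the change. By reversibility, the Poincar\'e inequality for $\nu\otimes\nu$ and Lemma~\ref{lem:good},
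\[
\Var\Xi\le C\eta^{-\rho}\cdot\eta^{-6}\cdot\eta^{B-3}\le\eta^{\rho}.
\]
Since $\sum_v\xi_v\beta_v=\Cov(g(Y),\Xi)$, we obtain $\sum_v\beta_v^2\le\eta^\rho\Var_\nu g$. Thus
\begin{equation}\label{eq:transport}
\sum_{v\in H\setminus U_a}\Cov_\nu(g,Y_v)^2\le C\eta^{-1}\cD_A(g)+2\eta^\rho\Var_\nu g .
\end{equation}

Let $P$ be the kernel of one unit of time of cluster moves, and put $D_A=\langle f,(I-P)f\rangle_\nu$. By the spectral theorem, $\cD_A(Pf)\le D_A$ and $\Var_\nu(f-Pf)\le D_A$. Apply \eqref{eq:transport} to $Pf$, and apply the covariance bound of Lemma~\ref{lem:tree}(a) to $f-Pf$. This gives
\[
\sum_{v\notin U_a}b_\eta(v)^2\le C\eta^{-1}D_A+C\eta^\rho\Var_\nu f .
\]
The average of $D_A$ over $A$ is the Dirichlet form of a round. By \eqref{eq:crude}, the last term averages to at most $C\cE(f)$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:crude}}\label{app}

\begin{proof}[Proof of (a)]
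We use the entropy conservation argument of \cite{CE22}. Let $\mu=\mu_{H,r}$ with $0<r\le2$, and let $\xi\in\mathbb R^{V(H)}$. Tilting by the coordinates with $|\xi_v|\le r/2$ leaves slack $r/2$, so the covariance matrix has norm at most $C/r$ along this tilt. The other coordinates have $\ell_1$ norm at most $2|\xi|^2/r$. Hence
\[
\log\E_\mu e^{\langle\xi,X-\E X\rangle}\le C|\xi|^2/r.
\]
By the variational formula for relative entropy, every law $\mu'$ satisfies $|\E_{\mu'}X-\E_\mu X|^2\le(C/r)\,\mathrm{KL}(\mu'\|\mu)$.

Now localize $\mu_{H,t}$ for one unit of time. At time $s$, let $p'_s(v)$ be the occupation probability under the conditional law reweighted by $f^2$. Revealing $v$ multiplies $\E_sf^2$ by $z_v=p'_s(v)/p_s(v)$. So $\Ent_s(f^2)$ decreases in expectation at rate
\[
\E_sf^2\sum_vp_s(v)(z_v\log z_v-z_v+1)\le C\,\E_sf^2\,|p'_s-p_s|^2\le\frac C{t+s}\Ent_s(f^2).
\]
Thus $\Ent(f^2)\le Ct^{-\rho}\,\E\Ent_1(f^2)$. For fixed $\Delta$ and fugacity in $[\lambda_2,\lambda_1]$, the inequality $\Ent(f^2)\le C\cE(f)$ holds on all graphs of maximum degree at most $\Delta$ \cite{CLV21}. Applying it to the conditional models and averaging proves (a).
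\end{proof}

\begin{proof}[Proof of (b)]
A bound on this variance is also used for annealing in \cite{JLY26}; we give a direct argument. In a model with slack $r\in(0,2]$, \eqref{eq:I} gives $|\Cov(|X|,X_v)|\le|\sum_\gamma(-1)^{|\gamma|}w(\gamma)|$. Fix a child of the root. By Lemma~\ref{lem:l2}, every node in its subtree satisfies
\[
\sum_i\sqrt{pp_i}\le\min\{e^{-r/4},\ 1-c(p-1/d)^2\}.
\]
So the level sums of $Q$ in this subtree are nonincreasing, and their alternating sum is at most $1$ in absolute value. Writing $p_\gamma$ for the message of $\gamma$, we also get $\sum_\gamma Q(\gamma)\le C/r$ and $\sum_\gamma Q(\gamma)(p_\gamma-1/d)^2\le C$.

Recall that $w(\gamma)=\sqrt{p_1p_\gamma}\,Q(\gamma)$. By Cauchy--Schwarz, replacing $\sqrt{p_\gamma}$ by $d^{-1/2}$ changes the alternating sum of $w$ by at most $Cr^{-1/2}$. Hence $\Cov(|X|,X_v)^2\le\min\{C/r,n^2\}$. Applying \eqref{eq:cov} over one unit of time gives
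\[
\Var|X|\le Cn+Cn\int_0^1\min\{1/r,n^2\}\,dr\le Cn\log n.\qedhere
\]
\end{proof}

\end{document}
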